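\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\mass}{\mathbb{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

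\begin{document}

\title[Sharp trace estimates for closed forms]{Sharp Trace Estimates and Atomic Decompositions for Closed Forms on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a closed $k$-form of finite mass on a compact Riemannian manifold of dimension $n$, orthogonal to the harmonic forms, with $1\le k\le n-1$. We prove that its Riesz potential of order $\alpha\in(0,n)$ satisfies
\[
 \int|\I_\alpha F|\,\dd\nu\le C\,\mass(F)\,\sup_{p,\rho}\frac{\nu(B(p,\rho))}{\rho^{n-\alpha}},
\]
uniformly in $F$ and in the measure $\nu$, if and only if $\alpha>k$. At $\alpha=k$ the estimate holds for the fractional heat maximal function. These bounds, and the Lorentz estimates of Goodman, Hern\'andez and Spector, follow from a decomposition of $F$ into atoms of dimension $n-k$. For $2\le k\le n-2$ the results are new also in $\R^n$, where they answer for the exterior derivative questions of Rai\c{t}\u{a}, Spector and Stolyarov and of Spector, Stockdale and Stolyarov. Apart from the critical dimension, the decomposition extends to differential constraints of any order with variable coefficients.
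\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}
Let $F$ be a closed $k$-form on a compact Riemannian manifold $\M$ of dimension $n$, with $1\le k\le n-1$, and suppose that $F$ is orthogonal to the harmonic forms. Goodman, Hern\'andez and Spector \cite[Theorem 1.1]{GHS} proved that
\begin{equation}\label{eq:GHS}
 \|\I_\alpha F\|_{L^{n/(n-\alpha),1}}\le C\|F\|_{L^1},\qquad 0<\alpha<n,
\end{equation}
and deduced optimal Lorentz bounds for Hodge systems. Their proof reduces every degree to $k=n-1$, where closed forms decompose into curves.

A closed $k$-form should behave like a surface of dimension $n-k$, and the reduction to curves loses this information. The loss does not affect \eqref{eq:GHS}, but it matters for the trace inequality
\begin{equation}\label{eq:trace}
 \int|\I_\alpha F|\,\dd\nu\le C\|F\|_{L^1}\qquad\text{whenever }\nu(B(p,\rho))\le\rho^{n-\alpha}\text{ for all }p,\rho.
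\end{equation}
Testing on a surface shows that \eqref{eq:trace} requires $\alpha>k$. In $\R^n$ this condition is known to suffice for $k=1$ and $k=n-1$. For the other degrees, the best range we know of is $\alpha>n-1$; see \cite{RSS}.

We prove \eqref{eq:trace} for all $\alpha>k$ and in every degree, as part of a family of inequalities that contains \eqref{eq:GHS}. The main step is a monotonicity formula. The integral of a smoothed closed form over a suitably oriented $k$-disc does not increase when the disc and the smoothing scale shrink together, up to errors that are summable over all locations and scales.

\subsection{Notation and main results}
Throughout, $\M$ is a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge2$. It need not be orientable. Balls are closed. A form, or a section of a real vector bundle with a metric and a connection, has \emph{finite mass} if its coefficients are finite measures. We write $|F|$ for its variation measure, $\mass(F)=|F|(\M)$ for its mass, and $\pair{F,\xi}$ for its pairing with a continuous section $\xi$. Thus $\mass(F)=\|F\|_{L^1}$ for $F\in L^1$.

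Let $\Delta=-(\dd\dd^*+\dd^*\dd)$. For $F$ orthogonal to $\ker\Delta$, the Riesz potential is
\[
 \I_\alpha F(p)=\frac1{\Gamma(\alpha/2)}\int_0^\infty t^{\alpha/2-1}e^{t\Delta}F(p)\,\dd t,
\]
defined at every $p$ where the integral converges absolutely. For a non-negative Borel measure $\nu$ we put
\[
 \|\nu\|_\sigma=\sup_{p,\ \rho>0}\rho^{-\sigma}\nu(B(p,\rho)).
\]
We use the convention $L^{1,1}=L^1$. In the first two theorems, $1\le k\le n-1$, the $k$-form $F$ has finite mass and is orthogonal to the harmonic forms, and
\begin{equation}\label{eq:beta}
 \text{either}\quad \dd F=0\ \text{ and }\ \beta=n-k,\qquad\text{or}\quad \dd^*F=0\ \text{ and }\ \beta=k.
\end{equation}

\begin{theorem}\label{thm:riesz}
Let $0<\alpha<n$ and $1\le q\le n/(n-\alpha)$. If $q>1$ or $\alpha>n-\beta$, then there is $C=C(\alpha,q,\M)$ such that, for all such $F$ and all $\nu$,
\begin{equation}\label{eq:besov}
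 \int_0^\infty t^{\alpha/2-1}\|e^{t\Delta}F\|_{L^{q,1}(\nu)}\,\dd t\le C\|\nu\|_{q(n-\alpha)}^{1/q}\,\mass(F).
\end{equation}
In particular,
\begin{equation}\label{eq:riesz}
 \|\I_\alpha F\|_{L^{q,1}(\nu)}\le C\|\nu\|_{q(n-\alpha)}^{1/q}\,\mass(F).
\end{equation}
If $q=1$ and $\alpha\le n-\beta$, then \eqref{eq:riesz} fails on every $\M$, even for smooth $F$.
\end{theorem}

When $q=n/(n-\alpha)$ and $\nu$ is the volume measure, this is \cite[Theorems 1.1 and 1.7]{GHS}. When $q=1$, it is \eqref{eq:trace}. A maximal estimate remains true at the critical order $\alpha=n-\beta$.

\begin{theorem}\label{thm:max}
If $n-\beta\le\alpha<n$, then there is $C=C(\alpha,\M)$ such that, for all such $F$ and all $\nu$,
\begin{equation}\label{eq:max}
 \int_\M\sup_{t>0}t^{\alpha/2}|e^{t\Delta}F|\,\dd\nu\le C\|\nu\|_{n-\alpha}\,\mass(F).
\end{equation}
If $0<\alpha<n-\beta$, then \eqref{eq:max} fails on every $\M$, even for smooth $F$.
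\end{theorem}

Both estimates come from an atomic decomposition.

\begin{definition}\label{def:atom}
Let $0<\beta\le n$. A section $a$ of finite mass is a \emph{$\beta$-atom} if there is a ball $B=B(p_0,r)$, with $0<r\le\diam\M$, such that
\[
 \supp a\subset B,\qquad \bigl\||a|\bigr\|_\beta\le r^{-\beta},\qquad |\pair{a,\xi}|\le r\sup_B(|\xi|+|\nabla\xi|)
\]
for all smooth sections $\xi$. In particular $\mass(a)\le1$.
\end{definition}

\begin{theorem}\label{thm:atoms}
Let $1\le k\le n-1$, and let $F$ be a $k$-form such that $F$ and $\dd F$ have finite mass. Then $F=\sum_i\lambda_ia_i$, where the $a_i$ are $(n-k)$-atoms and
\[
 \sum_i|\lambda_i|\le C(\M)\bigl(\mass(F)+\mass(\dd F)\bigr).
\]
The same holds with $\dd^*$ in place of $\dd$ and $k$-atoms in place of $(n-k)$-atoms.
\end{theorem}

If we give up the critical dimension, the constraint can be much more general. Let $\A$ be a linear differential operator of order $m\ge1$ with smooth coefficients, acting on sections of a bundle $\mathcal E$, and let $\A_p(\xi)$ be its principal symbol. For $1\le\ell\le n$, consider the condition
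\begin{equation}\label{eq:wave}
 \begin{gathered}
 \text{for all $p\in\M$ and $e\in\mathcal E_p\setminus\{0\}$ there is an $\ell$-plane $\pi\subset T_p^*\M$}\\
 \text{such that $\A_p(\xi)e\ne0$ for all $\xi\in\pi\setminus\{0\}$.}
 \end{gathered}
\end{equation}
This says that the $\ell$-wave cone of \cite{ADHR} is trivial at every point. For $\ell=1$ it says that $\A_p$ is co-cancelling, in the sense of \cite{VS}, at every point.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:wave} and let $0<\beta<\ell$. If $F$ and $\A F$ have finite mass, then $F=\sum_i\lambda_ia_i$, where the $a_i$ are $\beta$-atoms and
\[
 \sum_i|\lambda_i|\le C\bigl(\mass(F)+\mass(\A F)\bigr).
\]
Suppose further that $\Delta$ is a self-adjoint, non-positive operator of Laplace type on $\mathcal E$ and that $F$ is orthogonal to $\ker\Delta$. Then, with $\mass(F)+\mass(\A F)$ in place of $\mass(F)$, the bounds \eqref{eq:besov} and \eqref{eq:riesz} hold if $q>1$ or $\alpha>n-\ell$, and \eqref{eq:max} holds if $n-\ell<\alpha<n$. The constants do not depend on $F$ or $\nu$.
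\end{theorem}

The case $\alpha=2<n$ of Theorem \ref{thm:riesz} is an estimate for the Poisson equation. For Hodge systems we obtain the following extension of \cite[Theorem 1.3]{GHS}.

\begin{corollary}\label{cor:hodge}
Let $1\le k\le n-1$. Let $F$ be a co-closed $(k-1)$-form and $G$ a closed $(k+1)$-form, both of finite mass and orthogonal to the harmonic forms, with $F=0$ if $k=1$ and $G=0$ if $k=n-1$. Then the solution $Z=\int_0^\infty(\dd e^{t\Delta}F+\dd^*e^{t\Delta}G)\,\dd t$ of $\dd^*Z=F$, $\dd Z=G$ satisfies
\[
 \|Z\|_{L^{q,1}(\nu)}\le C(q,\M)\|\nu\|_{q(n-1)}^{1/q}\bigl(\mass(F)+\mass(G)\bigr),\qquad 1<q\le\frac n{n-1}.
\]
\end{corollary}

Our last statement concerns the dimension stable spaces of Spector and Stolyarov \cite{SS}. An atom of $DS_\beta(\R^n)$ is a signed measure $a$ supported in a cube of side $r$, with integral zero, mass at most one, and $t^{(n-\beta)/2}|e^{t\Delta}a|\le r^{-\beta}$ for all $t>0$. The space consists of the weak-star limits of finite sums $\sum\lambda_ia_i$ with $\sum|\lambda_i|$ bounded, and the norm is the infimum of these bounds.

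\begin{corollary}\label{cor:DS}
Let $F$ be a vector measure of finite mass on $\R^n$. Its components belong to $DS_\beta(\R^n)$, with norm at most $C\mass(F)$, in each of the following cases:
\begin{enumerate}
\item[(a)] $F$ is a $k$-form, $1\le k\le n-1$, and \eqref{eq:beta} holds;
\item[(b)] $\A F=0$, where $\A$ is homogeneous, has constant coefficients and satisfies \eqref{eq:wave}, and $0<\beta<\ell$.
\end{enumerate}
In either case \eqref{eq:trace} holds on $\R^n$ for $n-\beta<\alpha<n$, and \eqref{eq:max} holds on $\R^n$ for $n-\beta\le\alpha<n$.
\end{corollary}

\subsection{Discussion}

\subsubsection{Lorentz estimates and trace inequalities}
Strong-type estimates for constrained $L^1$ fields go back to Bourgain and Brezis \cite{BB}, and Van Schaftingen \cite{VS} characterized the constant-coefficient constraints that admit them. In $\R^n$, the optimal Lorentz exponent was obtained by Hern\'andez and Spector \cite{HS} for divergence-free fields and by Stolyarov \cite{St1} for general constraints invariant under translations and dilations. An anisotropic version is in \cite{St4}. The case $\ell=1$ of Theorem \ref{thm:general} gives this exponent for all co-cancelling operators with smooth variable coefficients.

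Trace estimates with $q>1$ are close to this theory. In $\R^n$, bounds in $L^q(\nu)$ follow from the bounds for Lebesgue measure and classical trace theorems \cite{St1}; see also \cite{GRV}. We therefore claim little novelty for the case $q>1$ of Theorem \ref{thm:riesz} or for Corollary \ref{cor:hodge}.

The case $q=1$ is different, because the answer depends on the dimension of the constrained measures. Rai\c{t}\u{a}, Spector and Stolyarov \cite{RSS} settled it for divergence-free measures, and noted that the curl-free case follows from the inequality of Maz'ya and Meyers--Ziemer. They asked \cite[Open Question 1.1]{RSS} whether the trace inequality holds whenever $\alpha$ exceeds the codimension of the constrained measures. Positive results were known in a martingale model \cite{ASW,St3}. Corollary \ref{cor:DS} gives a positive answer for closed and co-closed forms of every degree, for $\alpha<n$.

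\subsubsection{Atomic decompositions}
Divergence-free measures lie in $DS_1$ by the decomposition into curves in \cite{HS}. Its extension to metric spaces is the main tool of \cite{GHS}. Spector, Stockdale and Stolyarov \cite{SSS} used the coarea formula to show that gradients lie in $DS_{n-1}$. They asked \cite[Open Question 1.13]{SSS} whether $Af\in DS_\ell$ for every $\ell$-cancelling operator $A$.

Corollary \ref{cor:DS}(a) answers this question for $A=\dd$ and $A=\dd^*$. Part (b) gives $Af\in DS_\beta$ for all $\beta<\ell$ when $A$ is elliptic; see Remark \ref{rem:elliptic}. We do not reach $\beta=\ell$ for general operators. Also, unlike the curves used in \cite{HS,GHS}, our atoms need not satisfy the constraint.

\subsubsection{The method and its sources}
The $L^1$ norms of successive smoothings of $F$ telescope, and where the increment is small, $F$ is close to a fixed vector times a positive measure. This idea, and the use of compactness to exploit it, are due to Ayoush, Stolyarov and Wojciechowski \cite{ASW} and to Stolyarov \cite{St1}. The link between Harnack inequalities and dimension is from \cite{St2}. The projection argument in Lemma \ref{lem:rankone} follows the idea of \cite{ADHR}.

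Heat flow methods have recently also given non-concentration estimates for constrained measures \cite{GR}, and scale-invariant bounds on thin sets for first-order constraints \cite{DGPR}. We do not use these results, and we have not determined how far \cite{DGPR} overlaps with the first-order case of our results.

We add three steps. First, we iterate a Harnack inequality at a fixed point and carry the errors additively (Section \ref{sec:harnack}), which avoids the combinatorial part of \cite{St1}. Second, the flux through discs removes the multiplicative loss at each scale and so reaches the critical dimension (Section \ref{sec:flux}). Third, a weighted martingale expansion converts the pointwise bound into atoms (Section \ref{sec:atoms}). That step uses the familiar device of a random grid, as in \cite{NTV}. The passage from atoms to potentials follows \cite{HS,RSS,SS,GHS}, and the counterexample extends the one for curves in \cite{RSS}.

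\section{Preliminaries}

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the manifold, the operators, the exponents, and the parameters $L,b$ introduced below.

\subsection{The Euclidean setting}\label{ss:setting}
Until the end of Section \ref{sec:atoms}, $F$ is a finite measure on $\R^n$ with values in a finite-dimensional Euclidean space, and
\begin{equation}\label{eq:pde}
 \sum_{|\gamma|=m}\partial^\gamma(A_\gamma F)=\sum_{|\gamma|<m}\partial^\gamma G_\gamma.
\end{equation}
Here the $A_\gamma$ are Lipschitz matrix functions and the $G_\gamma$ are finite measures. Put
\[
 \mu_F=|F|+\sum_\gamma|G_\gamma|,\qquad \A_x=\sum_{|\gamma|=m}A_\gamma(x)\partial^\gamma.
\]
Let $\mathcal B$ be a homogeneous constant-coefficient operator of order $m$, and let $e$ be a unit vector. We call $(\mathcal B,e)$ an \emph{$\ell$-elliptic pair} if $\mathcal B(\xi)e\neq0$ for all non-zero $\xi$ in some $\ell$-plane. We consider two cases.
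\begin{enumerate}
\item[(G)] The pairs $(\A_x,e)$, with $x\in\R^n$ and $|e|=1$, lie in a compact set of $\ell$-elliptic pairs, and $0<\beta<\ell$.
\item[(D)] $F$ is a $k$-form with $1\le k\le n-1$, $\A_x=\dd$ for all $x$, and $\beta=n-k$.
\end{enumerate}
Let $e$ be a unit $k$-covector. If $\xi_1,\dots,\xi_j$ are independent and $\xi_i\wedge e=0$ for each $i$, then $e$ is divisible by $\xi_1\wedge\dots\wedge\xi_j$. So the kernel of $\xi\mapsto\xi\wedge e$ has dimension at most $k$, with equality only if $e$ is simple. Hence
\begin{equation}\label{eq:algebra}
 \begin{gathered}
 (\dd,e)\text{ is always $(n-k)$-elliptic,}\\
 \text{and is $(n-k+1)$-elliptic if $e$ is not simple.}
 \end{gathered}
\end{equation}

\subsection{Smoothing and cubes}
Let $L\ge n+4$ and let $b\ge20L$ be an integer. Both will be chosen later. Set $r_j=b^{-j}$. Fix a smooth probability density $\eta$ supported in $B(0,1)$ and positive on $B(0,1/2)$, and define
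\[
 \eta_j=r_j^{-n}\eta(\cdot/r_j),\qquad\varphi_j=\eta_j*\eta_{j+1}*\eta_{j+2}*\cdots,\qquad u_j=\varphi_j*F.
\]
Then $\varphi_j=r_j^{-n}\varphi_0(\cdot/r_j)$ is a smooth probability density supported in $B(0,2r_j)$. For $i<j$ we have $u_i=K_{i,j}*u_j$, where $K_{i,j}=\eta_i*\dots*\eta_{j-1}$. This kernel is the convolution of $\eta_i$ with a probability measure supported in $B(0,r_i/4)$. Thus it is supported in $B(0,2r_i)$, and
\begin{equation}\label{eq:K}
 K_{i,j}\le C_nr_i^{-n}\ \text{ on }\R^n,\qquad K_{i,j}\ge c_nr_i^{-n}\ \text{ on }B(0,r_i/4),
\end{equation}
with positive constants $c_n,C_n$ independent of $L$ and $b$.

For $z\in[0,1)^n$ and $j\ge0$, let $\D_j$ consist of the cubes $z+r_j(v+[0,1)^n)$ with $v\in\mathbb Z^n$. We call $\D=\bigcup_{j\ge0}\D_j$ a \emph{grid}. Sums over cubes always run over $\D$. A cube $Q$ has side $r_Q$ and centre $x_Q$, and we put
\[
 Q^*=B(x_Q,3Lr_Q),\qquad Q^{**}=B(x_Q,4Lr_Q).
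\]
If $\dist(x,Q)\le2r_Q$, then $B(x,2Lr_Q)\subset Q^*$.

\subsection{The excess}
For a vector $w$ and a unit vector $e$, let
\[
 \ex(w,e)=|w|-\langle w,e\rangle\ge0.
\]
By convexity, $\ex(K*u,e)\le K*\ex(u,e)$ for every probability density $K$. We also have
\begin{equation}\label{eq:ex0}
 \bigl|w-|w|e\bigr|^2=2|w|\ex(w,e).
\end{equation}
This gives, for unit vectors $e,e'$ and $c>0$,
\begin{gather}
 |e-e'|^2|w|\le4\ex(w,e)+4\ex(w,e'),\label{eq:ex1}\\
 \langle w,\tau\rangle\ge\frac c2|w|-\frac4c\ex(w,e)\qquad\text{if }\langle e,\tau\rangle\ge c\text{ and }|\tau|\le2.\label{eq:ex2}
\end{gather}
For \eqref{eq:ex2}, apply the arithmetic-geometric mean inequality to the bound $\langle w,\tau\rangle\ge c|w|-2(2|w|\ex(w,e))^{1/2}$.

\begin{lemma}\label{lem:dir}
For every grid there are unit vectors $e_Q$ and numbers $\eps_Q\ge0$ such that $\sum_Qr_Q^n\eps_Q\lesssim\mu_F(\R^n)$ and, for $Q\in\D_j$,
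\begin{equation}\label{eq:dir}
 \ex(u_i,e_Q)+r_j^m|\A_{x_Q}u_i|\le\eps_Q\quad\text{on }Q^*,\qquad i=j,\,j+1,\,j+2.
\end{equation}
Moreover $|u_0|\le\eps_Q$ on $Q^*$ when $Q\in\D_0$.
\end{lemma}

\begin{proof}
For $Q\in\D_j$, let $e_Q$ minimize $\int_{Q^{**}}\ex(u_{j+3},e)$ over unit vectors $e$, and let $I_Q$ be the minimum. Given $y\in Q$, take a unit vector $e$ with $\langle u_{j-1}(y),e\rangle=|u_{j-1}(y)|$. Since $Q^{**}\subset B(y,r_{j-1}/4)$, the lower bound in \eqref{eq:K} gives
\begin{align*}
 c_nr_{j-1}^{-n}I_Q&\le\bigl(K_{j-1,j+3}*\ex(u_{j+3},e)\bigr)(y)\\
 &=\bigl(K_{j-1,j+3}*|u_{j+3}|\bigr)(y)-|u_{j-1}(y)|.
\end{align*}
Integrating over $y\in Q$ and summing over $Q\in\D_j$, we obtain
\[
 \sum_{Q\in\D_j}I_Q\lesssim\|u_{j+3}\|_{L^1}-\|u_{j-1}\|_{L^1}.
\]
The norms $\|u_j\|_{L^1}$ increase with $j$ and are at most $\mass(F)$. Hence $\sum_QI_Q\lesssim\mass(F)$.

Let $j\le i\le j+2$. On $Q^*$ we have $\ex(u_i,e_Q)\le K_{i,j+3}*\ex(u_{j+3},e_Q)\lesssim r_j^{-n}I_Q$. By \eqref{eq:pde},
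\[
 \A_{x_Q}u_i=\sum_{|\gamma|=m}\partial^\gamma\varphi_i*\bigl((A_\gamma(x_Q)-A_\gamma)F\bigr)+\sum_{|\gamma|<m}\partial^\gamma\varphi_i*G_\gamma.
\]
Since the $A_\gamma$ are Lipschitz and $r_j\le1$, this is $O(r_j^{1-m-n}\mu_F(Q^{**}))$ on $Q^*$. Thus
\[
 \eps_Q=Cr_j^{-n}\bigl(I_Q+r_j\mu_F(Q^{**})\bigr)
\]
satisfies \eqref{eq:dir} and the bound for $u_0$ if $C$ is large. The balls $Q^{**}$ of one generation have bounded overlap and $\sum_{j\ge0}r_j\le2$, which gives the summability.
\end{proof}

\section{Pointwise bounds via a Harnack inequality}\label{sec:harnack}

This section and the next prove the following estimate. Here we treat case (G).

\begin{theorem}\label{thm:pointwise}
In cases \textup{(G)} and \textup{(D)}, one can choose $L$ and $b$, independently of $F$ and of the grid, so that for all $Q\in\D_j$ and all $x$ with $\dist(x,Q)\le2r_j$,
\begin{equation}\label{eq:pointwise}
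 r_j^{n-\beta}|u_j(x)|\lesssim\sum_{R\supseteq Q}r_R^{n-\beta}\eps_R.
\end{equation}
\end{theorem}

In the next three lemmas, $\K$ is a compact set of $\ell$-elliptic pairs and $U$ is the open unit ball. We begin with measures that have no excess.

\begin{lemma}\label{lem:rankone}
There is $C_0=C_0(\K)$ with the following property. If $(\mathcal B,e)\in\K$ and $\mu\ge0$ is a finite measure on $U$ with $\mathcal B(e\mu)=0$ in $U$, then
\[
 \mu(B(0,\rho))\le C_0\rho^\ell\mu(U),\qquad0<\rho\le1/2.
\]
\end{lemma}

\begin{proof}
Let $P(\xi)=|\mathcal B(\xi)e|^2$, so that $P(\partial)\mu=0$ in $U$. By compactness there is an $\ell$-plane $\pi$ on which $P(\xi)\ge c|\xi|^{2m}$, with $c=c(\K)>0$. Take cutoffs $\chi_0,\dots,\chi_{2\ell+1}\in C_c^\infty(U)$ with values in $[0,1]$, all equal to $1$ on $B(0,1/2)$, such that $\chi_i=1$ on $\supp\chi_{i+1}$. Let $f_i$ be the push-forward of $\chi_i\mu$ under the orthogonal projection onto $\pi$.

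By the Leibniz rule, $P(\partial)(\chi_{i+1}\mu)=\sum_{|\gamma|<2m}\partial^\gamma(c_\gamma\mu)$ with $|c_\gamma|\le C\chi_i$. Pushing forward removes every term with a derivative normal to $\pi$. Since also $f_{i+1}\le f_i$, the Fourier transform on $\pi$ gives
\[
 (1+P(\xi))\widehat f_{i+1}(\xi)=\sum_{|\gamma|<2m}\xi^\gamma\,\widehat g_\gamma(\xi)
\]
for complex measures $g_\gamma$ with $|g_\gamma|\le Cf_i$.

The multipliers $\xi^\gamma/(1+P(\xi))$ are symbols of order $-1$, and hence of order $-1/2$, uniformly over $\K$. By a dyadic decomposition in $\xi$, their kernels are integrable functions bounded by $C|y|^{1/2-\ell}$. All the $f_i$ are supported in the unit ball, so
\[
 f_{i+1}\le C\psi*f_i,\qquad\psi(y)=|y|^{1/2-\ell}\one_{\{|y|\le2\}}.
\]
Since $\psi\in L^{(2\ell+1)/(2\ell)}(\pi)$, Young's inequality shows that the convolution of $2\ell+1$ copies of $\psi$ is bounded. Thus $f_{2\ell+1}$ has density at most $C\mu(U)$. Finally, $\mu(B(0,\rho))\le f_{2\ell+1}(\pi\cap B(0,\rho))$.
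\end{proof}

\begin{lemma}\label{lem:stable}
For $0<\rho\le1/2$ there is $C(\rho,\K)$ with the following property. If $(\mathcal B,e)\in\K$, and $u$ is smooth on $\overline U$ with $\ex(u,e)+|\mathcal Bu|\le\eps$ there, then
\[
 \int_{B(0,\rho)}|u|\le2C_0\rho^\ell\int_U|u|+C(\rho,\K)\,\eps.
\]
\end{lemma}

\begin{proof}
If not, there are $(\mathcal B_i,e_i)\in\K$ and fields $v_i$ such that
\[
 \int_U|v_i|=1,\qquad\int_{B(0,\rho)}|v_i|>2C_0\rho^\ell,\qquad\sup_U\bigl(\ex(v_i,e_i)+|\mathcal B_iv_i|\bigr)\to0.
\]
Pass to a subsequence along which $(\mathcal B_i,e_i)\to(\mathcal B,e)\in\K$ and $|v_i|\to\mu$ weakly-star in $U$. Then $\mu(U)\le1$ and $\mu(B(0,\rho))\ge2C_0\rho^\ell$. By \eqref{eq:ex0} and the Cauchy--Schwarz inequality, $v_i-|v_i|e_i\to0$ in $L^1(U)$. Therefore $\mathcal B(e\mu)=0$, contradicting Lemma \ref{lem:rankone}.
\end{proof}

\begin{lemma}[Harnack inequality]\label{lem:harnack}
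There is $C_1=C_1(\K,L)$, independent of $b$, with the following property. If $Q\in\D_j$, $(\A_{x_Q},e_Q)\in\K$ and $\dist(x,Q)\le2r_j$, then
\[
 \sup_{B(x,Lr_{j+1})}|u_{j+1}|\le C_1b^{n-\ell}\inf_{B(x,r_j/8)}|u_j|+C\eps_Q.
\]
\end{lemma}

\begin{proof}
Write $B=B(x,r_j/8)$ and $\rho=8(L+1)/b\le1/2$. Use $u_{j+1}=\eta_{j+1}*u_{j+2}$, and then apply Lemma \ref{lem:stable} to $u_{j+2}$, rescaled from $B$ to $U$. By \eqref{eq:dir},
\begin{align*}
 \sup_{B(x,Lr_{j+1})}|u_{j+1}|&\le C_nr_{j+1}^{-n}\int_{B(x,(L+1)r_{j+1})}|u_{j+2}|\\
 &\le2C_nC_0\rho^\ell b^n\,r_j^{-n}\int_B|u_{j+2}|+C\eps_Q.
\end{align*}
For every $y\in B$, \eqref{eq:K} and \eqref{eq:dir} give
\[
 c_nr_j^{-n}\int_B|u_{j+2}|\le\bigl(K_{j,j+2}*|u_{j+2}|\bigr)(y)\le\langle u_j(y),e_Q\rangle+\eps_Q.
\]
The claim follows with $C_1=2C_nC_0(8L+8)^\ell/c_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointwise} in case \textup{(G)}]
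Take $L=n+4$, and then $b$ so large that $C_1b^{\beta-\ell}\le1$. For $i\le j$, let $Q_i\in\D_i$ contain $Q$. Then $\dist(x,Q_i)\le2r_i$, so Lemma \ref{lem:harnack} gives
\[
 r_{i+1}^{n-\beta}|u_{i+1}(x)|\le r_i^{n-\beta}|u_i(x)|+Cr_i^{n-\beta}\eps_{Q_i},\qquad0\le i<j.
\]
Sum over $i$ and use $|u_0(x)|\le\eps_{Q_0}$.
\end{proof}

\section{The critical dimension via flux through discs}\label{sec:flux}

When $\beta=\ell$, the preceding iteration loses a factor $C_1$ at each scale. In case (D) we avoid this loss by following a flux in place of the value $|u_i(x)|$.

Identify $k$-vectors with $k$-covectors, and let $\mathbb G$ be the set of simple unit $k$-vectors. This is a compact embedded manifold on which $SO(n)$ acts transitively. Hence, for $\tau,\tau'\in\mathbb G$, there is a rotation $O$ that takes $\tau$ to $\tau'$ and satisfies
\begin{equation}\label{eq:rotation}
 |O-\mathrm{Id}|\le C(n)|\tau-\tau'|.
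\end{equation}

Fix $Q\in\D_j$ and $x$ with $\dist(x,Q)\le2r_j$. For $i\le j$, let $Q_i\in\D_i$ contain $Q$, and write $e_i=e_{Q_i}$ and $\eps_i=\eps_{Q_i}$. Let $\tau_i$ be a point of $\mathbb G$ nearest to $e_i$. Comparison with the coordinate $k$-vectors shows that $\langle e_i,\tau_i\rangle\ge\binom nk^{-1/2}$. Let $D_i$ be the flat $k$-disc with centre $x$, radius $Lr_i$ and orienting $k$-vector $\tau_i$. Define
\[
 \Theta_i=\int_{D_i}u_i=\int_{D_i}\langle u_i,\tau_i\rangle\,\dd\mathcal H^k,\qquad\theta_i=\inf_{B(x,r_i/8)}|u_i|.
\]
By \eqref{eq:ex2} and \eqref{eq:dir}, there is $c_1=c_1(n)>0$ such that
\begin{equation}\label{eq:lower}
 \Theta_i\ge c_1r_i^k\theta_i-Cr_i^k\eps_i.
\end{equation}

\begin{proposition}\label{prop:flux}
One can choose $L$ and $b$, depending only on $n$, so that
\[
 \Theta_{i+1}\le\Theta_i+Cr_i^k(\eps_i+\eps_{i+1}),\qquad0\le i<j.
\]
\end{proposition}

\begin{proof}
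We distinguish three cases, using a small number $\kappa>0$. The first case fixes $\kappa$ and $L$, and the second then fixes $b$.

\emph{Case 1: $\dist(e_i,\mathbb G)<\kappa$ and $|e_{i+1}-e_i|<\kappa$.}
Here $|\tau_{i+1}-e_{i+1}|\le|\tau_i-e_{i+1}|<2\kappa$, so $|\tau_{i+1}-\tau_i|<4\kappa$. Let $O$ take $\tau_i$ to $\tau_{i+1}$ as in \eqref{eq:rotation}, and translate so that $x=0$. Since $u_i=\eta_i*u_{i+1}$,
\begin{equation}\label{eq:average}
 \Theta_i=\int\eta_i(v)\Bigl(\int_{D_i-v}u_{i+1}\Bigr)\dd v.
\end{equation}

We bend each disc $D_i-v$, keeping its boundary fixed, until it contains $D_{i+1}$. Let $g\colon D_i\to[0,1]$ be smooth, with $g(y)=1$ for $|y|\le Lr_i/2$, $g=0$ on $\partial D_i$, and $|\nabla g|\le3/(Lr_i)$. For $|v|\le r_i$ define
\[
 \Phi_v(y)=g(y)Oy+(1-g(y))(y-v),\qquad y\in D_i.
\]
The differential of $\Phi_v$ differs from the inclusion map by at most $4|O-\mathrm{Id}|+3/L$. Hence the image $\tau(y)$ of $\tau_i$ under this differential satisfies
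\[
 |\tau(y)-e_i|\le C(n)(\kappa+1/L).
\]
Fix $\kappa$ and $L$ so that the right-hand side is at most $1/2$. Then \eqref{eq:ex2} and \eqref{eq:dir} give
\[
 \langle u_{i+1}(\Phi_v(y)),\tau(y)\rangle\ge-8\eps_i,\qquad y\in D_i.
\]
On $\{|y|\le Lr_{i+1}\}$ the map $\Phi_v$ equals $O$ and parametrizes $D_{i+1}$ with its orientation. Using the last inequality on the rest of $D_i$, we get
\begin{equation}\label{eq:bent}
 \int_{D_i}\Phi_v^*u_{i+1}\ge\Theta_{i+1}-Cr_i^k\eps_i.
\end{equation}

The straight-line homotopy from $y\mapsto y-v$ to $\Phi_v$ is stationary on $\partial D_i$. It stays in $B(0,(L+1)r_i)\subset Q_i^*$ and sweeps out $(k+1)$-dimensional volume $O(r_i^{k+1})$. Since $|\dd u_{i+1}|\le\eps_i/r_i$ on $Q_i^*$, Stokes' theorem gives
\[
 \Bigl|\int_{D_i}\Phi_v^*u_{i+1}-\int_{D_i-v}u_{i+1}\Bigr|\lesssim r_i^k\eps_i.
\]
Combining this with \eqref{eq:average}, \eqref{eq:bent} and $\int\eta_i=1$ proves the claim.

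\emph{Case 2: $\dist(e_i,\mathbb G)\ge\kappa$.}
By \eqref{eq:algebra}, the pairs $(\dd,e)$ with $\dist(e,\mathbb G)\ge\kappa$ form a compact set of $(n-k+1)$-elliptic pairs. Let $C_1$ be the constant of Lemma \ref{lem:harnack} for this set, and let $\omega_k$ be the volume of the unit $k$-disc. Then
\[
 \Theta_{i+1}\le\omega_k(Lr_{i+1})^k\bigl(C_1b^{k-1}\theta_i+C\eps_i\bigr)\le\frac{\omega_kL^kC_1}b\,r_i^k\theta_i+Cr_i^k\eps_i.
\]
Since $C_1$ does not depend on $b$, we may fix $b\ge\omega_kL^kC_1/c_1$. The claim now follows from \eqref{eq:lower}.

\emph{Case 3: $|e_{i+1}-e_i|\ge\kappa$.}
The disc $D_{i+1}$ lies in both $Q_i^*$ and $Q_{i+1}^*$. By \eqref{eq:ex1} and \eqref{eq:dir}, $|u_{i+1}|\le4\kappa^{-2}(\eps_i+\eps_{i+1})$ on it. Thus $\Theta_{i+1}\le Cr_i^k(\eps_i+\eps_{i+1})$, while $\Theta_i\ge-Cr_i^k\eps_i$ by \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointwise} in case \textup{(D)}]
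The case $j=0$ is part of Lemma \ref{lem:dir}, which also gives $\Theta_0\lesssim\eps_0$. For $j\ge1$, Proposition \ref{prop:flux} then yields $\Theta_{j-1}\le C\sum_{i<j}r_i^k\eps_i$. Apply Lemma \ref{lem:harnack} to $Q_{j-1}$ with $\ell=n-k$, and use \eqref{eq:lower}:
\[
 r_j^k|u_j(x)|\lesssim r_{j-1}^k(\theta_{j-1}+\eps_{j-1})\lesssim\sum_{i<j}r_i^k\eps_i.
\]
Since $k=n-\beta$, this proves \eqref{eq:pointwise}.
\end{proof}

\section{From pointwise bounds to atoms}\label{sec:atoms}

We now prove the Euclidean form of the decomposition. The parameters $L,b$ are those of Theorem \ref{thm:pointwise}.

\begin{theorem}\label{thm:euclid}
In cases \textup{(G)} and \textup{(D)} there are a grid, numbers $\lambda_Q\ge0$ with $\sum_Q\lambda_Q\lesssim\mu_F(\R^n)$, and measures $f_Q$ such that
\begin{equation}\label{eq:decomp}
 F=\sum_{Q\in\D_0}F(Q)\one_Q+\sum_{Q\in\D}f_Q,
\end{equation}
where $\supp f_Q\subset\overline Q$, $f_Q(\R^n)=0$ and $\bigl\||f_Q|\bigr\|_\beta\lesssim\lambda_Qr_Q^{-\beta}$.
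\end{theorem}

The first step replaces the smooth averages $u_j$ by averages over cubes.

\begin{lemma}\label{lem:cubes}
There are a grid and numbers $E_Q\ge0$ with $\sum_QE_Q\lesssim\mu_F(\R^n)$ such that
\[
 |F(Q)|\le r_Q^\beta\sum_{R\supseteq Q}E_Rr_R^{-\beta}\qquad\text{for all }Q\in\D.
\]
\end{lemma}

\begin{proof}
Put $W_i=\eta_i*|u_{i+1}|-|u_i|\ge0$. These functions do not depend on the grid, and $\sum_{i\ge0}\int W_i\le\mass(F)$. For $Q\in\D_j$ let
\[
 Z_i(Q)=\{y:\dist(y,\partial Q)\le2r_i\},\qquad T_Q=\sum_{i\ge j}\int_{Z_i(Q)}W_i.
\]
Choose the shift $z\in[0,1)^n$ uniformly at random. For fixed $y$ and $i\ge j$, the expected number of cubes $Q\in\D_j$ with $y\in Z_i(Q)$ is $O(r_i/r_j)$. Therefore the expectation of $\sum_QT_Q$ is $O(\mass(F))$. By Fubini's theorem, almost surely $|F|(\partial Q)=0$ for all $Q$. Fix a grid with this property and with $\sum_QT_Q\lesssim\mass(F)$.

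Let $Q\in\D_j$, and for $i\ge j$ set
\[
 X_i=\bigl(|\varphi_i*(\one_QF)|-|u_i|\bigr)_+.
\]
Outside $Z_i(Q)$ the function $\varphi_i*(\one_QF)$ equals $u_i$ or $0$, so $X_i=0$ there. At every point,
\[
 |\varphi_i*(\one_QF)|\le\eta_i*(|u_{i+1}|+X_{i+1})=|u_i|+W_i+\eta_i*X_{i+1}.
\]
Thus $\int X_i\le\int_{Z_i(Q)}W_i+\int X_{i+1}$. Also $\int X_i\le|F|(\{\dist(\cdot,\partial Q)\le4r_i\})$, which tends to zero. It follows that $\int X_j\le T_Q$, and so
\[
 |F(Q)|\le\int|\varphi_j*(\one_QF)|\le\int_{\{\dist(\cdot,Q)\le2r_j\}}|u_j|+T_Q.
\]
By Theorem \ref{thm:pointwise} and Lemma \ref{lem:dir}, we may take $E_Q=Cr_Q^n\eps_Q+T_Q$.
\end{proof}

Lemma \ref{lem:cubes} bounds $|F(Q)|$, but an atom needs a bound on its variation. The difference between the two is measured by
\[
 \delta_Q=\sum_{Q'\text{ child of }Q}|F(Q')|-|F(Q)|\ge0,\qquad\sum_Q\delta_Q\le\mass(F).
\]
We work in one cube $Q_0\in\D_0$ at a time and discard those with $|F|(Q_0)=0$. After adding $|F|(Q_0)$ to $E_{Q_0}$, we may assume that $E_{Q_0}>0$.

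\begin{lemma}\label{lem:weights}
There are numbers $\lambda_Q\ge E_Q$, for $Q\subseteq Q_0$, such that
\[
 \sum_{Q\subseteq Q_0}\lambda_Q\le\sum_{Q\subseteq Q_0}(E_Q+\delta_Q)
\]
and such that $h(Q)=\sum_{R\supseteq Q}\lambda_Rr_R^{-\beta}$ satisfies
\begin{equation}\label{eq:carleson}
 |F(S)|\le h(S)r_S^\beta,\qquad\sum_{R\subseteq S}\frac{\delta_R}{h(R)}\le r_S^\beta\qquad\text{for all }S\subseteq Q_0.
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:carleson} holds whenever $\lambda_Q\ge E_Q$ for all $Q$. For the second, consider at first only the finitely many cubes $Q\subseteq Q_0$ of generation at most $J$. Maximize
\[
 \Psi(\lambda)=\sum_R\delta_R\log h(R)-\sum_R\lambda_R
\]
subject to $\lambda_R\ge E_R$. A maximizer exists, since $\Psi$ is continuous and tends to $-\infty$ at infinity. At a maximizer,
\[
 \frac{\partial\Psi}{\partial\lambda_S}=r_S^{-\beta}\sum_{R\subseteq S}\frac{\delta_R}{h(R)}-1\le0,
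\]
with equality if $\lambda_S>E_S$. Consequently
\[
 \sum_S(\lambda_S-E_S)=\sum_R\frac{\delta_R}{h(R)}\sum_{S\supseteq R}(\lambda_S-E_S)r_S^{-\beta}\le\sum_R\delta_R.
\]
Now let $J\to\infty$ along a subsequence on which every $\lambda_S$ converges. Each $h(R)$ is a finite sum and so converges too. Both bounds pass to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Fix $Q_0$ and take $\lambda$ and $h$ from Lemma \ref{lem:weights}. Let
\[
 F_j=\sum_{R\in\D_j,\ R\subseteq Q_0}r_j^{-n}F(R)\one_R,\qquad w_R=(F_{j+1}-F_j)\one_R\quad(R\in\D_j).
\]
Each $w_R$ has integral zero. Let $\widehat Q$ denote the parent of $Q$, with the convention $h(\widehat Q_0)=0$, and put $c_Q=h(Q)^2-h(\widehat Q)^2$. Then
\begin{equation}\label{eq:cQ}
 \sum_{Q\supseteq R}c_Q=h(R)^2,\qquad0\le c_Q\le2h(Q)\lambda_Qr_Q^{-\beta}.
\end{equation}
For $J\ge1$ define
\[
 f_Q^J=c_Q\sum_{R\subseteq Q,\ r_R>r_J}\frac{w_R}{h(R)^2}.
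\]
By \eqref{eq:cQ}, $\sum_Qf_Q^J=F_J-F_0$. We claim that, uniformly in $J$,
\begin{equation}\label{eq:morrey}
 \int_S|f_Q^J|\lesssim\lambda_Q(r_S/r_Q)^\beta\qquad\text{for all cubes }S\subseteq Q.
\end{equation}

We may assume $r_Q>r_J$. For $s\ge h(Q)$ set
\[
 \mathcal T_s=\{R\subseteq Q:r_R>r_J,\ h(R)\le s\},\qquad g_s=r_Q^{-n}F(Q)\one_Q+\sum_{R\in\mathcal T_s}w_R.
\]
Since $h$ does not decrease from parent to child, $\mathcal T_s$ is a finite tree with root $Q$. On each maximal subcube of $Q$ not in $\mathcal T_s$, the function $g_s$ is constant and equals the average of $F$. For $S\in\mathcal T_s$, telescoping and \eqref{eq:carleson} give
\[
 \int_S|g_s|=|F(S)|+\sum_{R\in\mathcal T_s,\ R\subseteq S}\delta_R\le sr_S^\beta+s\sum_{R\subseteq S}\frac{\delta_R}{h(R)}\le2sr_S^\beta.
\]
Any other $S\subseteq Q$ lies in a maximal subcube $S'\notin\mathcal T_s$, whose parent belongs to $\mathcal T_s$. Since $\beta\le n$,
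\[
 \int_S|g_s|\le(r_S/r_{S'})^n\,2s(br_{S'})^\beta\le2b^\beta sr_S^\beta.
\]
The constant term of $g_s$ has mass $|F(Q)|(r_S/r_Q)^n\le sr_S^\beta$ on $S$. So $\sum_{R\in\mathcal T_s}w_R$ has mass $O(sr_S^\beta)$ on every $S\subseteq Q$. Now
\[
 f_Q^J=c_Q\int_{h(Q)}^\infty\Bigl(\sum_{R\in\mathcal T_s}w_R\Bigr)\frac{2\,\dd s}{s^3}.
\]
Hence $\int_S|f_Q^J|\lesssim c_Qr_S^\beta/h(Q)$, and \eqref{eq:morrey} follows from \eqref{eq:cQ}.

Covering balls by boundedly many cubes of comparable size, we deduce that $\bigl\||f_Q^J|\bigr\|_\beta\lesssim\lambda_Qr_Q^{-\beta}$. Pass to a subsequence along which every $f_Q^J$ converges weakly-star to a measure $f_Q$. The support condition, the vanishing integral and the growth bound pass to the limit. We have $F_J\to\one_{Q_0}F$ weakly-star, and $\mass(f_Q^J)\lesssim\lambda_Q$ with $\sum_Q\lambda_Q<\infty$. Dominated convergence therefore gives $\sum_Qf_Q=\one_{Q_0}F-F_0$. Summing over $Q_0$ proves \eqref{eq:decomp}.
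\end{proof}

\section{Proofs of the main results}

\subsection{Atomic decompositions on the manifold}

\begin{proof}[Proof of Theorem \ref{thm:atoms} and of the decomposition in Theorem \ref{thm:general}]
Take a finite smooth partition of unity such that each member $\chi$ is supported in the ball $B(0,1)$ of a chart whose image contains $B(0,3)$, with the bundles trivial over the chart. It suffices to decompose $\chi F$.

The commutator $[\A,\chi]$ has order at most $m-1$. Write $\A(\chi F)=\chi\A F+[\A,\chi]F$ in coordinates and in divergence form. This shows that $\chi F$ satisfies \eqref{eq:pde}, where the $A_\gamma$ are the principal coefficients of $\A$ and
\[
 \mu_{\chi F}(\R^n)\lesssim\mass(F)+\mass(\A F).
\]
Only the values of $A_\gamma$ on $B(0,1)$ enter \eqref{eq:pde}. We extend them to $\R^n$ by composing with the nearest-point projection onto that ball. Under \eqref{eq:wave} we are then in case (G).

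For $\A=\dd$, the coordinate frame puts us in case (D). For $\A=\dd^*$, orient the chart and apply case (D) to the $(n-k)$-form $\star(\chi F)$. This gives $\beta=k$.

Apply Theorem \ref{thm:euclid}, multiply \eqref{eq:decomp} by a smooth cutoff $\zeta$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$, and return to $\M$. The chart is bi-Lipschitz on $B(0,2)$. So $\zeta f_Q$ is supported in a ball $B$ of radius $r$ comparable to $r_Q$, with $r\le\diam\M$, and $\bigl\||\zeta f_Q|\bigr\|_\beta\lesssim\lambda_Qr^{-\beta}$.

For a smooth section $\xi$ we have $\pair{\zeta f_Q,\xi}=\int\widetilde\xi\cdot\dd f_Q$, where $\widetilde\xi$ is the coordinate expression of $\zeta\xi$ multiplied by a fixed smooth matrix. Since $f_Q$ has integral zero,
\[
 |\pair{\zeta f_Q,\xi}|\lesssim\lambda_Qr_Q\sup_{\overline Q}|\nabla\widetilde\xi|\lesssim\lambda_Qr\sup_B(|\xi|+|\nabla\xi|).
\]
Thus $\zeta f_Q$ is $C\lambda_Q$ times a $\beta$-atom. Each term $\zeta F(Q)\one_Q$ with $Q\in\D_0$ is $C|F(Q)|$ times a $\beta$-atom with $r=\diam\M$.
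\end{proof}

\subsection{Riesz potential bounds}

Let $\Delta$ be a self-adjoint, non-positive operator of Laplace type, for example the Hodge Laplacian. We use the asymptotic expansion of its heat kernel \cite[Theorem 2.30]{BGV}: for $0<t\le1$ and large $N$,
\begin{equation}\label{eq:expansion}
 \mathrm p_t(p,p')=\frac{e^{-d(p,p')^2/4t}}{(4\pi t)^{n/2}}\sum_{i=0}^Nt^iV_i(p,p')+R_{N,t}(p,p').
\end{equation}
Here $d$ is the Riemannian distance, the $V_i$ are smooth and supported near the diagonal, $V_0(p,p)=\mathrm{Id}$, and $\|R_{N,t}\|_{C^l}=O(t^{N-n/2-l/2})$. Write $s=\sqrt t$. Taking $N$ large gives, for $i,j\in\{0,1\}$ and $s\le1$,
\begin{equation}\label{eq:kernel}
 |\nabla_p^i\nabla_{p'}^j\mathrm p_t|\lesssim s^{-i-j}P_s,\qquad P_s(p,p')=s^{-n}\bigl(1+d(p,p')/s\bigr)^{-n-2}.
\end{equation}
Summing over dyadic annuli gives
\begin{equation}\label{eq:annuli}
 \int P_s(p,p')\,\dd\nu(p')\lesssim s^{\sigma-n}\|\nu\|_\sigma,\qquad0<\sigma\le n.
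\end{equation}
We also use the interpolation inequality \cite[Appendix B]{GHS}, valid on any measure space,
\begin{equation}\label{eq:interp}
 \|f\|_{L^{q,1}}\le C(q)\|f\|_{L^1}^{1/q}\|f\|_{L^\infty}^{1-1/q}.
\end{equation}

\begin{proposition}\label{prop:atomsbounds}
Let $F=\sum_i\lambda_ia_i$ be orthogonal to $\ker\Delta$, where the $a_i$ are $\beta$-atoms and $0<\beta<n$. With $\sum_i|\lambda_i|$ in place of $\mass(F)$, the bound \eqref{eq:besov} holds if $q>1$ or $\alpha>n-\beta$, and \eqref{eq:max} holds if $n-\beta\le\alpha<n$. Both remain true if $e^{t\Delta}$ is replaced by $\sqrt t\,\nabla e^{t\Delta}$.
\end{proposition}

\begin{proof}
Let $H_t$ be either operator. Put $\sigma=q(n-\alpha)$, with $q=1$ in the case of \eqref{eq:max}, and normalize $\|\nu\|_\sigma=1$. Then $\nu(\M)\lesssim1$.

For $t\ge1$, write $e^{t\Delta}=e^{\Delta/2}e^{(t-1)\Delta}e^{\Delta/2}$. The outer factors have smooth kernels, and the middle one decays exponentially in $L^2$ on $(\ker\Delta)^\perp$. Hence
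\begin{equation}\label{eq:large}
 \sup_\M|H_tF|\lesssim e^{-ct}\mass(F),\qquad t\ge1.
\end{equation}
This handles $t\ge1$ in both estimates. It remains to treat $s=\sqrt t\le1$ for a single atom $a$, with ball $B(p_0,r)$.

Write $\varrho(p)=d(p,p_0)$. By \eqref{eq:kernel}, \eqref{eq:annuli} and the three conditions of Definition \ref{def:atom},
\begin{align}
 |H_ta|&\lesssim s^{\beta-n}r^{-\beta}&&\text{on }\M,\label{eq:a1}\\
 |H_ta|&\lesssim s^2\varrho^{-n-2}&&\text{where }\varrho>2r,\label{eq:a2}\\
 |H_ta|&\lesssim(r/s)P_s(\cdot,p_0)&&\text{if }s\ge r.\label{eq:a3}
\end{align}
Fubini's theorem and \eqref{eq:annuli} also give $\|H_ta\|_{L^1(\nu)}\lesssim s^{\sigma-n}$.

If $s\ge r$, then \eqref{eq:a3}, \eqref{eq:annuli} and \eqref{eq:interp} give
\[
 s^\alpha\|H_ta\|_{L^{q,1}(\nu)}\lesssim r/s.
\]
If $s\le r$ and $q>1$, then the $L^1(\nu)$ bound, \eqref{eq:a1} and \eqref{eq:interp} give
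\[
 s^\alpha\|H_ta\|_{L^{q,1}(\nu)}\lesssim(s/r)^{\beta(1-1/q)}.
\]
If $s\le r$ and $q=1$, we use \eqref{eq:a1} where $\varrho\le2r$ and \eqref{eq:a2} elsewhere, and get
\[
 s^\alpha\|H_ta\|_{L^1(\nu)}\lesssim(s/r)^{\alpha+\beta-n}+(s/r)^{\alpha+2}.
\]
Under our hypotheses all the exponents are positive. Integrating against $\dd s/s$ proves \eqref{eq:besov}.

For \eqref{eq:max} we have $\sigma=n-\alpha\le\beta$. By \eqref{eq:a1} for $s\le r$ and \eqref{eq:a3} for $s\ge r$, we have $s^\alpha|H_ta|\lesssim r^{-\sigma}$ everywhere. By \eqref{eq:a2} for $s\le r$ and \eqref{eq:a3} for $s\ge r$, we have $s^\alpha|H_ta|\lesssim r\varrho^{-\sigma-1}$ where $\varrho>2r$. Therefore
\[
 \int\sup_{s\le1}s^\alpha|H_ta|\,\dd\nu\lesssim\int\frac{r\,\dd\nu}{(r+\varrho)^{\sigma+1}}\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the estimates in Theorems \ref{thm:riesz}, \ref{thm:max} and \ref{thm:general}]
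Combine Proposition \ref{prop:atomsbounds} with the atomic decompositions. In Theorem \ref{thm:general}, choose $\beta\in(n-\alpha,\ell)$ when $\alpha>n-\ell$, and any $\beta\in(0,\ell)$ otherwise. By \eqref{eq:besov} and Minkowski's inequality, the integral defining $\I_\alpha F$ converges absolutely $\nu$-almost everywhere and satisfies \eqref{eq:riesz}.
\end{proof}

\subsection{PDE bounds}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
The form $Z=\dd\I_2F+\dd^*\I_2G$ solves the system because $\dd$ and $\dd^*$ commute with $\I_2=(-\Delta)^{-1}$. With $H_t=\sqrt t\,\nabla e^{t\Delta}$,
\[
 |Z|\lesssim\int_0^\infty t^{-1/2}\bigl(|H_tF|+|H_tG|\bigr)\,\dd t.
\]
Each of $F$ and $G$ is either zero or has degree between $1$ and $n-1$. Apply Theorem \ref{thm:atoms} and Proposition \ref{prop:atomsbounds} with $\alpha=1$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of the negative statements in Theorems \ref{thm:riesz} and \ref{thm:max}]
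Let $\Sigma$ be the boundary of a smooth embedded $(\beta+1)$-disc in an oriented chart. Define a $k$-form $F$ of finite mass by $\pair{F,\xi}=\int_\Sigma\star\xi$ in the closed case, and by $\pair{F,\xi}=\int_\Sigma\xi$ in the co-closed case. By Stokes' theorem, $F$ annihilates all co-closed forms in the first case and all closed forms in the second. So $F$ satisfies \eqref{eq:beta} and is orthogonal to the harmonic forms. The smooth forms $F_\epsilon=e^{\epsilon\Delta}F$, $0<\epsilon\le1$, have the same two properties and uniformly bounded mass.

Write $F=\tau\,\mathcal H^\beta|_\Sigma$, where $\tau$ is a smooth $k$-form on $\M$ with $|\tau|\le1$, and $|\tau|=1$ on $\Sigma$. Since $V_0(p,p)=\mathrm{Id}$, the expansion \eqref{eq:expansion} gives
\[
 \langle\mathrm p_t(p,p')\tau(p'),\tau(p)\rangle\ge ct^{-n/2}e^{-d(p,p')^2/4t}-C
\]
for $p'\in\Sigma$ when $t$ and $d(p,p')$ are small. After enlarging $C$, this holds for all $p\in\M$ and $0<t\le2$. Let $\delta=\dist(\cdot,\Sigma)$. Integrating over $\Sigma$, we find
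\begin{equation}\label{eq:below}
 \langle e^{t\Delta}F,\tau\rangle\ge ct^{(\beta-n)/2}\one_{\{\delta^2\le t\}}-C,\qquad0<t\le2.
\end{equation}
Together with \eqref{eq:large}, this gives
\[
 |\I_\alpha F_\epsilon|\ge c\int_{\delta^2}^1t^{\alpha/2-1}(t+\epsilon)^{(\beta-n)/2}\,\dd t-C\qquad\text{where }\delta\le1.
\]

If $\alpha=n-\beta$, take $\nu=\mathcal H^\beta|_\Sigma$. Then $\|\nu\|_{n-\alpha}<\infty$, while $|\I_\alpha F_\epsilon|\to\infty$ uniformly on $\Sigma$ as $\epsilon\to0$. So \eqref{eq:riesz} fails for $q=1$.

If $\alpha<n-\beta$, take $\dd\nu=\delta^{-\alpha}\,\dd V$, where $V$ is the volume measure. A small ball $B(p,\rho)$ has measure $O(\rho^{n-\alpha})$ if $\delta(p)\ge2\rho$. Otherwise its measure is at most
\[
 C\rho^\beta\int_0^{3\rho}y^{n-\beta-1-\alpha}\,\dd y\lesssim\rho^{n-\alpha}.
\]
Thus $\|\nu\|_{n-\alpha}<\infty$. As $\epsilon\to0$, the lower limit of $|\I_\alpha F_\epsilon|$ is at least $c\delta^{\alpha+\beta-n}-C$ near $\Sigma$. The same is true of $\sup_tt^{\alpha/2}|e^{t\Delta}F_\epsilon|$, by taking $t=\delta^2$ and using \eqref{eq:below}. Since $\delta^{\beta-n}$ is not $V$-integrable near $\Sigma$, Fatou's lemma shows that \eqref{eq:riesz} with $q=1$ and \eqref{eq:max} both fail.
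\end{proof}

By Proposition \ref{prop:atomsbounds}, this example also shows that the dimension of the atoms in Theorem \ref{thm:atoms} cannot be increased.

\subsection{Special case: Euclidean space}

\begin{proof}[Proof of Corollary \ref{cor:DS}]
The Hodge star reduces co-closed forms to closed ones. In both (a) and (b), \eqref{eq:pde} then holds with $G_\gamma=0$ and is invariant under dilations. Apply Theorem \ref{thm:euclid} to the push-forward of $F$ under $x\mapsto x/\Lambda$, and scale back. The first sum in \eqref{eq:decomp} becomes a function of mass at most $\mass(F)$ that is bounded by $\Lambda^{-n}\mass(F)$. It tends to zero weakly-star as $\Lambda\to\infty$.

Each remaining term has integral zero and mass $O(\lambda_Q)$. If $r$ is the side of its cube after scaling, then \eqref{eq:annuli}, which also holds in $\R^n$, gives $t^{(n-\beta)/2}|e^{t\Delta}f_Q|\lesssim\lambda_Qr^{-\beta}$. So the components of $f_Q$ are $C\lambda_Q$ times atoms of $DS_\beta$, and $\sum_Q\lambda_Q\lesssim\mass(F)$ uniformly in $\Lambda$. Truncating the series and letting $\Lambda\to\infty$ proves the first assertion.

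The last assertion follows from \cite[Theorems B and C]{SS}. These state that \eqref{eq:trace} holds for $n-\beta<\alpha<n$, and \eqref{eq:max} for $n-\beta\le\alpha<n$, with the $DS_\beta$ norm in place of the mass.
\end{proof}

\begin{remark}\label{rem:elliptic}
Let $A$ be a homogeneous constant-coefficient operator with injective symbol. Suppose that $A$ is $\ell$-cancelling, that is, each $e\ne0$ lies outside $\sum_{\xi\in\pi}\operatorname{im}A(\xi)$ for some $\ell$-plane $\pi$. As in \cite{VS}, the symbol
\[
 \A=\det(A^*A)\,\mathrm{Id}-A\operatorname{adj}(A^*A)A^*
\]
satisfies $\ker\A(\xi)=\operatorname{im}A(\xi)$ for $\xi\neq0$. Hence \eqref{eq:wave} holds, and Corollary \ref{cor:DS}(b) applies to every $F=Af$ of finite mass. For the symmetric gradient we can take $\ell=n-1$ and $\pi=v^\perp$, where $\langle ev,v\rangle\ne0$. So symmetric gradients satisfy \eqref{eq:trace} for all $1<\alpha<n$.
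\end{remark}

\end{document}
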